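\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\tG}{\widetilde G}
\newcommand{\bG}{\overline G}
\newcommand{\tf}{\tilde f}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}

\title[The Discrete Spectrum of BD Covers]{The Shimura Correspondence for the\\ Discrete Spectrum of Brylinski-Deligne Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
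Let $G$ be a split reductive group over a number field, with simply-connected derived group, and let $n$ be odd and prime to the order of the Weyl group. We prove that the discrete part of the trace formula for a nondegenerate $n$-fold Brylinski-Deligne cover of $G$ is equal to that of $G$, with no local hypothesis on the representations. Outside the near equivalence classes of unitary Eisenstein series, this determines the genuine discrete spectrum, with its multiplicities, from the linear one. More generally, we compare the covers of degrees $mn$ and $m$ for any $m$ prime to $n$.
\end{abstract}

\maketitle

\section{\bf Introduction}

According to Langlands and Arthur, the automorphic spectrum of a reductive group is governed by its dual group. The nonlinear covers constructed by Brylinski and Deligne \cite{BD} also have dual groups, and Weissman \cite{W} and Gan-Gao \cite{GG} have proposed that the same principle applies to them. A cover should then have essentially the same spectrum as the linear group with the same dual group. Among the problems which close \cite{GG} are those of finding this functorial transfer by a comparison of trace formulas, and of determining the multiplicities in the genuine discrete spectrum \cite[\S 14, (f)--(h)]{GG}. We carry out such a comparison for groups of every type, when the degree is prime to the order of the Weyl group.

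\subsection{\bf Shimura correspondences}
The prototype is Shimura's lift of modular forms of half-integral weight \cite{Sh}. For the double cover of ${\rm Sp}_{2r}$, one now has the work of Gan-Ichino \cite{GI} and W.W. Li \cite{L4}. In higher degree, Flicker \cite{F} treated $\GL_2$, and Kazhdan-Patterson \cite{KP} and Flicker-Kazhdan \cite{FK} studied $\GL_r$, the latter by a simple trace formula. The closest precedent for this paper is the work of Mezo \cite{Me}, who compared the invariant trace formulas of $\GL_r$ and its covers along the lines of \cite{AC}, under an assumption on the degree. For general groups, Savin \cite{Sa} and others have matched Iwahori-Hecke algebras, and W.W. Li \cite{L1,L2,L3} has established Arthur's trace formula for covers. Both of these will be essential for us.

\subsection{\bf The $n$-th power map}
Let $G$ be a split connected reductive group over a number field $F$, with simply-connected derived group, split maximal torus $T_0$, cocharacter lattice $Y$ and Weyl group $W$. A BD extension of $G$ is determined up to isomorphism by a $W$-invariant quadratic form $Q$ on $Y$ \cite[\S 2.9]{GG}. Fix $m\geq 1$ and $n>1$ with $\mu_{mn}\subset F$. Let $\bG$ and $\tG$ be the covers of degrees $m$ and $mn$. The main case is $m=1$, where $\bG=G$. Throughout, we assume:
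\begin{equation}\label{E:H}
\text{$n$ is prime to $2m|W|$, and $B_Q$ is a perfect pairing on $Y/nY$.}
\end{equation}
This hypothesis passes to Levi subgroups, and it forces $F$ to be totally imaginary. If $G$ is simple and $Q$ takes the value $1$ on short coroots, the second condition follows from the first. For $m=1$, one may thus take any $n$ prime to $6$ for $G_2$ and $F_4$, and any $n$ prime to $210$ for $E_8$.

Genuine representations of both covers are defined by one injective character $\epsilon$ of $\mu_{mn}$, and test functions are anti-genuine. The group $\bG$ is the quotient of $\tG$ by $\mu_n$. For $\delta\in\bG$, we put
\[ [\delta]=\tilde\delta^{\,n}\in\tG, \qquad \text{where $\tilde\delta$ is any lift of $\delta$.} \]
Call $\delta$ {\em $n$-regular} if the centraliser of $\delta^n$ in $G$ is a torus. Write $J(\delta,f)$ for the orbital integral, multiplied by $|D(\delta)|^{1/2}$ where $D$ is the Weyl discriminant. A function $f$ on $\bG_v$ is a {\em transfer} of a function $\tf$ on $\tG_v$ if
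\[ J(\delta,f)=J([\delta],\tf)\quad\text{for all $n$-regular $\delta$.} \]
All test functions are finite under a maximal compact subgroup, and we shall see that each $\tf$ has a transfer.

\subsection{\bf Results of this paper}
Let $S$ be a sufficiently large finite set of places, containing the archimedean ones and those dividing $mn$. For $v\notin S$, the map $[\,\cdot\,]$ on the centres of the covering tori identifies the Satake parameters of $\tG_v$ with those of $\bG_v$. By a {\em type} we mean a pair $\tau=(\nu,c)$, where $\nu$ is an infinitesimal character of $G(F_\infty)$ and $c=(c_v)_{v\notin S}$ is a family of Satake parameters. A representation of $\bG(\A)$, respectively $\tG(\A)$, has type $\tau$ if it is unramified outside $S$ with parameters $c$, and its infinitesimal character is $\nu$, respectively $\nu/n$.

Let $A_G^+\cong\R_{>0}^d$ be the usual split central subgroup of $G(\A)$. Arthur's distribution $I_{\rm disc}$, recalled in \S\ref{S:global}, is the trace on the genuine part of $L^2_{\rm disc}(A_G^+G(F)\backslash\bG(\A))$ plus certain terms induced from proper Levi subgroups. Let $I_\tau$ be its part of type $\tau$, regarded as a distribution on $\bG_S$. Define $\tilde I_\tau$ on $\tG_S$ in the same way.

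\begin{thm}\label{T:A}
For every type $\tau$, every test function $\tf$ on $\tG_S$ and every transfer $f$ of $\tf$, one has
\[ \tilde I_\tau(\tf)=I_\tau(f). \]
\end{thm}

In particular, no endoscopic group intervenes in passing from $\bG$ to $\tG$. Let $V_\tau$ and $\tilde V_\tau$ be the parts of type $\tau$ of the two discrete spectra, viewed as representations of $\bG_S$ and $\tG_S$. Call $\tau$ {\em Eisenstein} if it is the type of a representation induced from a constituent of $L^2_{\rm disc}(A_M^+M(F)\backslash\overline M(\A))$ for a proper Levi subgroup $M$. Only unitary induction is allowed here, so the next theorem applies to residual and CAP types as well, such as that of the trivial representation.

\begin{thm}\label{T:B}
If $\tau$ is not Eisenstein, then $\tr(\tf\,|\,\tilde V_\tau)=\tr(f\,|\,V_\tau)$ for all $\tf$. Thus $V_\tau$ determines $\tilde V_\tau$ up to isomorphism.
\end{thm}

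When the two representations have finite length, the Weyl integration formula and the product formula for $n$ turn this into an identity between their characters, multiplied by $|D|^{1/2}$:
\begin{equation}\label{E:char}
\Phi_{\tilde V_\tau}([\delta])=\sum_{t\in T(F_S),\ t^n=1}\Phi_{V_\tau}(t\delta),\qquad T=Z_G(\delta).
\end{equation}
The genuine character is the sum of the character of $V_\tau$ over all $n$-th roots.

\begin{cor}\label{C:C}
Let $m=1$.
\begin{itemize}
\item[(i)] Every type in the genuine discrete spectrum occurs in $L^2(A_G^+G(F)\backslash G(\A))$. Hence the partial L-functions attached in \cite[\S 12]{GG} to representations of the dual group, and to the splitting defined by $[\,\cdot\,]$, are automorphic L-functions of $G$.
\item[(ii)] Let $\pi$ occur in the discrete spectrum of $G$, be spherical at infinity, and have a type $\tau$ which is not Eisenstein. Suppose that for each finite $v\in S$, the supercuspidal support $(M,\sigma)$ of $\pi_v$ is trivial on the $n$-torsion of the split centre of $M$. Then $\tau$ occurs in the genuine discrete spectrum.
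\item[(iii)] Let $\pi$ and $\tilde\pi$ be spherical at infinity and have the same type, which is not Eisenstein. Suppose that for each finite $v\in S$ they are irreducible principal series $I(\chi_v)$ and $I(\tilde\chi_v)$, where $[t]$ acts on $\tilde\chi_v$ by $\chi_v(t)$. Then $\pi$ and $\tilde\pi$ have the same multiplicity in the two discrete spectra.
\end{itemize}
\end{cor}

The primes dividing $|W|$ are not treated: they remain in $m$. Nor do we prove that the local transfer carries irreducible characters to irreducible characters. The general form of our multiplicity statement is the character identity of Theorem \ref{T:B}.

\subsection{\bf The method}
The $n$-th power map goes back to \cite{F,KP}, and the summation of weighted orbital integrals over roots of unity to \cite{Me}. As in Labesse's treatment of base change \cite{La2}, we compare {\em noninvariant} trace formulas. The point is to find enough pairs of functions whose weighted orbital integrals match exactly. At a finite place, wild or not, such pairs come from Fourier transforms on Lie algebras (\S\ref{S:finite}). At a complex place, we show that exact matching is preserved by functions of the Casimir operator (\S\ref{S:complex}). Arthur's multiplier argument then isolates the discrete terms (\S\ref{S:global}). Finally, a lemma on affine Hecke algebras removes an auxiliary support condition and separates the Satake parameters (\S\ref{S:hecke}).

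\section{\bf Good Elements}

Centralisers of semisimple elements of $G$ are connected. For a Levi subgroup or a torus $M$, let $A_M$ be its maximal split central torus and $\fa_M=X_*(A_M)\otimes\R$. We use one letter for an element of a cover and its image in $G$. The proofs in this section rest on one fact: for a subgroup $\Gamma\subset W$, taking $\Gamma$-invariants is exact at the primes dividing $n$. For instance, $A_M[n]=(Y/nY)^{W_M}\otimes\mu_n$ when $M\supset T_0$.

\subsection{\bf Torsion points}
Let $k$ be $F$ or a completion of $F$.

\begin{lemma}\label{L:tors}
Let $T$ be a maximal $k$-torus, and let $M=Z_G(A_T)$ be the Levi subgroup in which $T$ is elliptic.
\begin{itemize}
\item[(a)] $T(k)[n]=A_M[n]$.
\item[(b)] For $t\in A_M[n]$, the centraliser $L_t$ of $t$ is a Levi subgroup, and $t\in A_{L_t}$.
\item[(c)] If $M\subset L_1,L_2\subset L$ and $\fa_M^L=\fa_M^{L_1}\oplus\fa_M^{L_2}$, then
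\[ A_M[n]/A_L[n]\ \cong\ A_M[n]/A_{L_1}[n]\times A_M[n]/A_{L_2}[n]. \]
\item[(d)] Any $\delta\in T(k)$ is of the form $t\delta_0$, with $t\in A_M[n]$ and $\delta_0$ central in $H=Z_G(\delta^n)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Galois group acts on $T[n]$ through $W$, whence (a). For (b), take $t\in T_0$ and write $t=y(\zeta)$, with $y\in Y$ fixed by the stabiliser of $t$ in $W$. If $\alpha(t)=1$, the reflection in $\alpha$ fixes $t$, so $\langle\alpha,y\rangle=0$. Thus $L_t=Z_G(y)$. In (c), the invariants of $\langle W_{L_1},W_{L_2}\rangle$ on $Y$ span $\fa_{L_1}\cap\fa_{L_2}=\fa_L$. So the natural map is injective, and the two sides have the same order.

For (d), note that $\pi_0(Z(H))$ is killed by $|W_H|$. Indeed, a character $x$ in the rational span of the roots of $H$ satisfies $|W_H|x=\sum_{w\in W_H}(x-wx)$. Hence $T[n]\to(T/Z(H))[n]$ is onto, and remains so on $k$-points. The image of $\delta$ lies in the target, and we lift it to $t$.
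\end{proof}

An element $t\in A_M[n]$ has a unique lift to $\bG$ of order dividing $n$. This lift is central in $\overline M$ and agrees with every splitting, so we denote it by $t$. One has
\begin{equation}\label{E:tdelta}
[t\delta]=[\delta]\qquad\text{for $\delta\in\overline M$.}
\end{equation}
To see this, view $\tG$ as the fibre product of $\bG$ and the $n$-fold cover. The identity is clear in $\bG$. In the $n$-fold cover, the $n$-th power map is multiplicative on elements with commuting images, as $n$ is odd. It kills the lifts of $y(\zeta)$, by the relations of \cite[\S 3.3]{GG}.

\subsection{\bf Good elements}
A regular semisimple element with centraliser $T$ is {\em good} for a cover if its lifts are central in the preimage of $T$. Orbital integrals of anti-genuine functions, weighted or not, are zero at the other regular elements.

\begin{lemma}\label{L:good}
A regular $\gamma\in T(F_v)$ is good for $\tG_v$ if and only if $\gamma=\delta^n$ with $\delta\in T(F_v)$ good for $\bG_v$. If $\gamma\in T(F)$ is good at every place, then it is an $n$-th power in $T(F)$.
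\end{lemma}

\begin{proof}
Let $E/k$ be the splitting field of $T$, with Galois group $\Gamma\subset W$. Then
\[ T(k)/T(k)^n=(Y\otimes E^\times/E^{\times n})^\Gamma. \]
For $k=F_v$, the commutator pairing of the $n$-fold cover over $E$ is $(a,b)_n^{B_Q(y,y')}$. It is $\Gamma$-invariant and perfect, and so it is perfect on the $\Gamma$-invariants. There it equals the $|\Gamma|$-th power of the pairing over $k$. This proves the first claim. The second follows from the displayed formula with $k=F$, since an element of $E^\times$ which is everywhere locally an $n$-th power is an $n$-th power.
\end{proof}

Thus the regular orbital integrals of $\tf$ and of its transfer determine each other. Characters are locally integrable on covers \cite{L2}, so traces depend only on these integrals.

\section{\bf Matching of Weighted Orbital Integrals}

\subsection{\bf Weights}
Fix a place $v$. Let $o$ be the point of the extended building, or of the symmetric space, fixed by the standard maximal compact subgroup $K$. For a parabolic subgroup $P=LN\supset T_0$, let $H_P$ be the horospherical coordinate with values in $\fa_L$. It satisfies $H_P(ulz)=H_L(l)+H_P(z)$ for $u\in N$ and $l\in L$, and it is the orthogonal projection on the apartment of $T_0$. Thus $H_P(xo)$ is the usual $H_P(x)$.

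Let $M\subset L$ be a Levi subgroup. Let $v_M^P(z)$ be the volume, in $\fa_M^L$, of the convex hull of the points $-H_{P'}(z)$, where $P'\subset P$ runs over the parabolic subgroups with Levi factor $M$. For a {\em base point} $b$ and a good regular $\gamma$ over $M$ with centraliser $T$, set
\[ J_M^P(\gamma,f)=|D(\gamma)|^{1/2}\int_{T\backslash G}f(x^{-1}\gamma x)\,v_M^P(xb)\,dx. \]
The definition extends to all $M$ and $P$ by conjugation. Unless otherwise stated, $b=o$, and then this is Arthur's integral $J_M^L(\gamma,f_P)$ of the constant term $f_P$.

\vskip 5pt
\noindent{\bf Definition:} A pair $(\tf,f)$ is {\em matched} (for the base point $b$) if, for all $M\subset L\subset P$ as above and all $n$-regular $\delta\in\overline M$,
\begin{align}
J_M^P(t\delta,f)&=J_M^P(\delta,f)\qquad\text{for $t\in A_L[n]$},\label{E:M1}\\
J_M^P([\delta],\tf)&=\sum_{t\in A_M[n]/A_L[n]}J_M^P(t\delta,f).\label{E:M2}
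\end{align}
The case $L=M$ says that $f$ is a transfer of $\tf$.

\subsection{\bf Descent and splitting}
The same definition makes sense over a set of places, with $M$ defined over $F$ and $A_M[n]$ embedded diagonally.

\begin{lemma}\label{L:formal}
(a) At a single place, it suffices to check the matching for $\delta$ elliptic in $M$.

(b) A tensor product of matched pairs is matched.
\end{lemma}

\begin{proof}
For $M_1\subset M$, the descent and splitting formulas of \cite[I, \S 7]{A4} read
\[ v_M^P=\sum_{L_1}d_{M_1}^L(M,L_1)\,v_{M_1}^{P_1},\qquad
v_M^P(z_1,z_2)=\sum_{L_1,L_2}d_M^L(L_1,L_2)\,v_M^{P_1}(z_1)v_M^{P_2}(z_2). \]
Here $P_i\subset P$ has Levi factor $L_i$, and a coefficient $d$ is zero unless its two arguments are complementary as in Lemma \ref{L:tors}(c). Since $A_L\subset A_{L_i}$, both formulas propagate (\ref{E:M1}). In each nonzero term of the first, Lemma \ref{L:tors}(c) identifies $A_M[n]/A_L[n]$ with $A_{M_1}[n]/A_{L_1}[n]$. In each nonzero term of the second, it factors the sum over $t$ into the two local sums. This gives (\ref{E:M2}).
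\end{proof}

By (\ref{E:tdelta}), matching holds on a whole $A_M[n]$-coset as soon as one element $\delta$ of the coset satisfies
\begin{equation}\label{E:star}
J_M^P(t\delta,f)=\begin{cases}J_M^P([\delta],\tf)&\text{if $t\in A_L[n]$,}\\ 0&\text{if $t\in A_M[n]\smallsetminus A_L[n]$.}\end{cases}
\end{equation}
At the finite places, we shall always verify this stronger property.

\section{\bf Nonarchimedean Case}\label{S:finite}

In this section $v$ is finite, and groups are identified with their $F_v$-points.

\subsection{\bf The unit element}

\begin{prop}\label{P:unit}
For $v\notin S$, the units of the two spherical Hecke algebras are matched.
\end{prop}

\begin{proof}
The constant term of a unit is a unit, so we may assume $P=G$. Let $\delta$ be elliptic in $M$. If $\delta^n$ is not conjugate into $K$, every term vanishes. Otherwise, the Iwasawa decomposition allows us to assume $\delta^n\in K\cap M$. Let $\delta=su$ be the topological Jordan decomposition in $G$. By Lemma \ref{L:tors}(d), we may translate $\delta$ by $A_M[n]$ so that $s$ is central in $H=Z_G(s^n)$. Then $s$ lies in the hyperspecial subgroup $K\cap H$, and $|D(\delta^n)|=|D(\delta)|$.

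We use the following result of Kottwitz \cite[Prop.~7.1]{Ko}: if $\sigma\in K$ has finite order prime to the residue characteristic and $x^{-1}\sigma x\in K$, then $x\in Z_G(\sigma)K$. Suppose that $x^{-1}\delta^nx\in K$. Then $x\in HK$, so $x^{-1}sx\in K$. Moreover $u$ is a limit of powers of $u^n$. Hence $x^{-1}\delta x\in K$. The converse is clear, and the units take the same value at $x^{-1}\delta x$ and $[x^{-1}\delta x]$. This gives the first case of (\ref{E:star}).

If $t\notin A_G[n]$, then $Z_G(ts)=H\cap L_t$ lies in the proper Levi subgroup $L_t$. The integrand for $t\delta$ is therefore supported on $L_tK$, where $v_M^G$ vanishes.
\end{proof}

\subsection{\bf Balanced functions}
Now let $v$ be any finite place. Fix a semisimple $\delta_0\in\bG$ whose image is central in $H=Z_G(\delta_0^n)$. Let $A$ be a maximal split torus of $H$, and let $K_H$ be the stabiliser of a special point in its apartment. By the functoriality of buildings \cite{Lan}, we may assume after conjugation that $A\subset T_0$ and that $K_H$ fixes a point $b$ in the apartment of $T_0$. This will be our base point.

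Write $h^{-1}\delta_0h=\zeta(h)\delta_0$ for $h\in H$, and put $\omega=\epsilon\circ\zeta^{-1}$. This character is trivial on the image of the simply-connected group $H_{sc}$, which has no nontrivial homomorphism to $K_2$ \cite{BD}. Orbital integrals on the Lie algebra $\fh$ will be twisted by $\omega$. For a parabolic subgroup $RN\supset A$ of $H$, normalise measures so that $K_H\cap R$ and $K_H\cap N$ have volume $1$.

Call $\varphi\in C_c^\infty(\fh)$ {\em balanced} if:
\begin{itemize}
\item $\varphi(k^{-1}Xk)\,\omega(k)=\varphi(X)$ for $k\in K_H$;
\item for every Levi subgroup $R\supset A$ of $H$, the constant term $\varphi_R(Z)=\int_{\mathfrak n}\varphi(Z+U)\,dU$ on $\mathfrak r$ is independent of the choice of $N$.
\end{itemize}
Let $\cU\subset\fh$ be the preimage of a small compact open neighbourhood of $0$ in the adjoint quotient of $\fh$.

\begin{lemma}\label{L:bal}
Every function in $C_c^\infty(\cU)$ has the same regular orbital integrals as a balanced one.
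\end{lemma}

\begin{proof}
Take a maximal torus $T\subset H$ with $A_T\subset A$ and $\omega|_T=1$, and a small compact open neighbourhood $C$ of a regular element in $\mathfrak t$. Define $\varphi_0(kXk^{-1})=\omega(k)$ for $k\in K_H$ and $X\in C$, and $\varphi_0=0$ elsewhere. We claim that $\varphi_0$ is balanced.

Suppose that $uZu^{-1}=kXk^{-1}$, with $u\in N$ and $Z\in\mathfrak r$. Then $k^{-1}u$ conjugates $A_R$ into $A_T\subset A$. The Weyl group of $A$ has representatives in $K_H$, so $k^{-1}u\in K_HR$. Since $K_H\cap RN=(K_H\cap N)(K_H\cap R)$, we get $u\in K_H$. Therefore
\[ (\varphi_0)_R(Z)=|\det({\rm ad}\,Z\,|\,\mathfrak n)|\cdot\varphi_0(Z), \]
which does not depend on $N$.

The Fourier transform commutes with constant terms, and so does multiplication by $1_\cU$. Hence the functions $1_\cU\cdot\hat\varphi_0$ are balanced. Consider a linear form on the space of orbital integrals of $C_c^\infty(\cU)$ which kills all of them. It is an $\omega$-equivariant distribution $d$ supported in $\cU$. It is invariant under $H_{sc}$, so by Harish-Chandra \cite[Thm.~4.4]{HC}, $\hat d$ is a locally integrable function, locally constant on the regular set. By equivariance, $\hat d$ vanishes at the regular elements on whose centraliser $\omega$ is nontrivial. It vanishes at the others because $\hat d(\varphi_0)=0$. Thus $d=0$, and the lemma follows.
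\end{proof}

\subsection{\bf Transfer near $\delta_0$}
Let $\varphi\in C_c^\infty(\cU)$ be balanced. We apply Harish-Chandra's descent, spreading $\varphi$ out by a small open subgroup of $G$ which fixes $b$. This gives a function $\tf$, supported on the conjugates of $\mu_{mn}[\delta_0e^{\cU}]$, such that
\[ J_M^P([\delta_0e^X],\tf)=|D^{\fh}(X)|^{1/2}\int_{T\backslash H}\varphi(h^{-1}Xh)\,\omega(h)\,v_M^P(hb)\,dh. \]
For $t\in A[n]$, the centraliser of $t\delta_0$ is the Levi subgroup $H_t=H\cap L_t$ of $H$. Descent at the points $t\delta_0$ gives a function $f$, supported on the conjugates of the sets $\mu_m t\delta_0e^{\cU\cap\fh_t}$, such that
\[ J_M^P(t\delta_0e^X,f)=|D^{\fh_t}(X)|^{1/2}\int_{T\backslash H_t}\varphi_{H_t}(h^{-1}Xh)\,\omega(h)\,v_M^P(hb)\,dh. \]
These prescriptions are consistent. Indeed, by taking $n$-th powers, one sees that the sets attached to $t$ and $t'$ can be conjugated to meet only if $t$ and $t'$ are conjugate in $H$. They are then conjugate under $K_H$, and the two formulas are equivalent by the equivariance of $\varphi$.

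Let us check that $(\tf,f)$ is matched for $b$. By Lemmas \ref{L:tors}(a) and \ref{L:formal}(a), it suffices to prove (\ref{E:star}) for $\delta=\delta_0e^X$, when the centraliser $T$ of $X$ satisfies $A_T=A_M\subset A$. Let $t\in A_M[n]$ and $h\in H_t$. Since $K_H$ fixes $b$, the Iwasawa decomposition of $H_t$ gives
\[ H_{P'}(hb)=H_{P'\cap H_t}(h)+b_M \]
for all $P'$ with Levi factor $M$, where $b_M$ is the projection of $b$ to $\fa_M$. So $v_M^P(hb)$ is the weight $v_{M\cap H}^{P\cap H_t}(h)$ for $H_t$ if $A_{L\cap H_t}=A_L$. Otherwise it is zero, for reasons of dimension.

If $t\notin A_L$, the weight is zero, because $t\in A_{L_t}\subset A_{L\cap H_t}$. If $t\in A_L$, then $L\cap H_t=L\cap H$. In that case, the two displayed integrals are either both zero, or are the same weighted orbital integral on $\mathfrak l\cap\fh$, applied to two constant terms of $\varphi$ with Levi factor $L\cap H$. These constant terms agree because $\varphi$ is balanced. This proves (\ref{E:star}).

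\subsection{\bf Existence of transfer}
If a semisimple $\gamma_0\in G$ is not an $n$-th power, then neither is $\gamma_0e^X$ for small $X$ centralising $\gamma_0$. By Lemma \ref{L:good}, all regular orbital integrals on $\tG$ vanish near $\gamma_0$. Otherwise $\gamma_0=\delta_0^n$ with $\delta_0$ as above, by Lemma \ref{L:tors}(d). We may now cut a given $\tf$ into finitely many pieces by invariant open and closed sets, descend each piece to $\fh$, and apply Lemma \ref{L:bal}. One may equally start from $f$ and descend at $\delta_0$. To summarise:

\begin{prop}\label{P:finite}
Every $\tf$ has a transfer. A function $f$ is a transfer if and only if its orbital integrals on each maximal torus $T$ are invariant under $T(F_v)[n]$.

Every pair consisting of $\tf$ and a transfer has the same regular orbital integrals as a finite sum of pairs $(\tf_i,f_i)$, each matched for some base point. If $\tf$ is supported on regular elements, one may take $\tf_i$ supported on regular elements and $f_i$ on $n$-regular elements.
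\end{prop}

\section{\bf Complex Case}\label{S:complex}

Here $G=G(\C)$ and $T=T_0(\C)$. The covers split and $[\delta]=\delta^n$. The orbital integrals of $K$-finite test functions are exactly the $W$-invariant, $(K\cap T)$-finite functions in $C_c^\infty(T)$ \cite{CD}. In particular, transfers exist.

\subsection{\bf Multipliers}
Let $\Omega$ be the Casimir operator of the real group $G$. We shift it by a constant so that $J(\gamma,\Omega f)=\Omega_TJ(\gamma,f)$, where $\Omega_T=\Delta+\bar\Delta$ and $\Delta$ is the holomorphic Laplacian of $T$. Let $\mathcal B$ be the algebra of entire functions $\beta$ satisfying an estimate
\[ |\beta(s^2)|\leq C(1+|s|)^Ce^{C|{\rm Re}\,s|}. \]
By Arthur's multiplier theorem \cite{A2}, there is a $K$-finite test function $\beta(\Omega)f$ with $\pi(\beta(\Omega)f)=\beta(\pi(\Omega))\pi(f)$ for all irreducible $\pi$. This operation commutes with constant terms. The support of $\beta(\Omega)^kf$ lies in $\{\log\|x\|\leq O(1+k)\}$. We let $\mathcal B$ act on pairs by
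\[ \beta\cdot(\tf,f)=(\beta(n^2\Omega)\tf,\ \beta(\Omega)f). \]

Let $\cM(G)$ be the space of matched pairs for which each $f_P$ is invariant under $A_L[n]$. Call a pair {\em almost matched} if it has this invariance, and its constant terms lie in $\cM(L)$ for all $P\neq G$. By the descent formula, it then satisfies (\ref{E:M2}) for $P=G$ and all $M\neq T$. It lies in $\cM(G)$ exactly when its {\em defect}
\[ \mathcal D(\delta)=J_T^G(\delta^n,\tf)-\sum_{t\in T[n]/A_G[n]}J_T^G(t\delta,f) \]
is zero.

If $u$ is in the unipotent radical of a Borel subgroup containing $T$, and $u^{-1}\gamma u$ lies in a fixed compact set, then $\|u\|$ is bounded by a negative power of $|D(\gamma)|$. Hence, on the support of the integrand,
\begin{equation}\label{E:log}
v_T^G(xo)\leq C(1+|\log|D(\gamma)||)^C.
\end{equation}
So $\mathcal D$ is compactly supported and lies in $L^p(T)$ for all $p<\infty$.

\subsection{\bf The Casimir equation}
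For a root $\alpha$, let $M_\alpha$ be the Levi subgroup with roots $\pm\alpha$. Put $\kappa(z)=z/(1-z)^2$. Arthur's differential equation \cite[\S 11]{A3} takes the form
\begin{equation}\label{E:cas}
J_T^G(\gamma,\Omega f)=\Omega_TJ_T^G(\gamma,f)+\sum_{\alpha>0}c_\alpha\,{\rm Re}\,\kappa(\alpha(\gamma))\cdot J_{M_\alpha}^G(\gamma,f),
\end{equation}
with constants $c_\alpha$ whose values we shall not need.

Let us recall the reason. On $|D(\gamma)|^{1/2}f(x^{-1}\gamma x)$, the holomorphic half of $\Omega$ acts by $\Delta-\sum_{\alpha>0}\kappa(\alpha(\gamma))C_\alpha$. Here $C_\alpha=E_\alpha E_{-\alpha}+E_{-\alpha}E_\alpha$ differentiates $x$ on the left, and it may be moved onto the weight by integration by parts. In Arthur's formula
\[ v_T^G(xo)=\lim_{\lambda\to0}\ \sum_Be^{-\lambda(H_B(x))}\theta_B(\lambda)^{-1}, \]
the operator $C_\alpha$ multiplies the term of a Borel subgroup $B$ by a constant times $\pm\lambda(\alpha^\vee)$, the sign being that of $\alpha$ for $B$. The sum of the terms with a given sign is the Laplace transform of the polyhedron obtained by adding a half-line in the direction $\mp\alpha^\vee$ to our convex hull. After multiplication by $\pm\lambda(\alpha^\vee)$, it tends to a constant times the volume of the projection along $\alpha^\vee$. This volume is $v_{M_\alpha}^G(xo)$.

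\begin{lemma}\label{L:cas}
If an almost matched pair $(\tf,f)$ has defect $\mathcal D$, then $(n^2\Omega\tf,\Omega f)$ has defect $\Omega_T\mathcal D$, in the sense of distributions on $T$.
\end{lemma}

\begin{proof}
First let $\delta$ lie off the walls $\alpha(\delta)^n=1$. Apply (\ref{E:cas}) at the points $t\delta$, and group the $t$ according to $\zeta=\alpha(t)\in\mu_n$. By (\ref{E:M2}) for $M_\alpha$, each group contributes $c_\alpha\,{\rm Re}\,\kappa(\zeta\alpha(\delta))J_{M_\alpha}^G(\delta^n,\tf)$. These terms cancel the corresponding term for $\tf$, since
\[ \sum_{\zeta\in\mu_n}\kappa(\zeta z)=n^2\kappa(z^n). \]

Next, consider a point which lies on a single wall. After a translation by $T[n]$, we may assume that $\alpha=1$ there. By \cite[Thm.~5.2]{A3}, there is a constant $\rho_\alpha$ such that
\[ J_T^G(\gamma,f)+\rho_\alpha\log|1-\alpha(\gamma)|\cdot J_{M_\alpha}^G(\gamma,f) \]
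extends continuously across such points, for every $f$. So does $J_{M_\alpha}^G(\gamma,f)$. Up to a continuous function, $\mathcal D$ is therefore equal to
\[ -\rho_\alpha\log\left|\frac{1-\alpha(\delta)^n}{1-\alpha(\delta)}\right|\cdot J_{M_\alpha}^G(\delta^n,\tf), \]
which is continuous too.

The walls have real codimension $2$. The second derivatives of a transversal cutoff function at scale $\varepsilon$ have bounded $L^1$-norm and transversal integral zero. Their pairing with a continuous function thus tends to $0$, and the equation holds across these points. The intersections of two walls have real codimension $4$. There the second derivatives of a cutoff are $O(\varepsilon^{-2})$ on a set of volume $O(\varepsilon^4)$, so their pairing with an $L^2$-function tends to $0$.
\end{proof}

\subsection{\bf Matched pairs}

\begin{prop}\label{P:complex}
(a) The space $\cM(G)$ is stable under $\mathcal B$.

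(b) It is stable under $(\tf,f)\mapsto(p(g)\tf(g),\,p(g^n)f(g))$, for any class function $p$ which is a polynomial in $g$ and $\bar g$.

(c) It contains a pair with nonzero orbital integrals.
\end{prop}

\begin{proof}
Part (b) is clear. We prove (a) and (c) by induction on the semisimple rank, the case of a torus being trivial. Let $\chi$ be a unitary character of $T$, with $\Omega_T\chi=x_\chi\chi$. For an almost matched pair, put $\ell_\chi=\int_T\mathcal D\chi$. By Lemma \ref{L:cas}, $\ell_\chi$ vanishes on the image of the operator $x-x_\chi\in\mathcal B$.

For (a), take a pair in $\cM(G)$. By induction, its images under $\mathcal B$ are almost matched. Any $\beta$ can be written as $\beta(x_\chi)+(x-x_\chi)\beta_1$ with $\beta_1\in\mathcal B$. Hence $\ell_\chi(\beta\cdot(\tf,f))=\beta(x_\chi)\ell_\chi(\tf,f)=0$ for all $\chi$, so the defect is zero.

For (c), let $\beta(s^2)$ be a Paley-Wiener function. Let $f_\beta$ be the $K$-biinvariant function whose spherical transform is $\chi\mapsto\beta(x_\chi)$, and let $\tf_\beta$ be the $K$-biinvariant function with transfer $f_\beta$. We show that all these pairs lie in $\cM(G)$. Their constant terms are pairs of the same kind, so they are almost matched by induction. Division by $x-x_\chi$ shows that
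\[ \ell_\chi(\tf_\beta,f_\beta)=c_\chi\,\beta(x_\chi) \]
for some $c_\chi$ independent of $\beta$. It remains to prove that $c_\chi=0$.

Let $j$ be the Jacobian of $\exp:\mathfrak p\to G/K$. Since $G$ is complex, the spherical transform of $f$ is the Euclidean Fourier transform of $j^{1/2}\cdot(f\circ\exp)$ \cite[Ch.~IV]{He}. Taking the latter to be a radial bump function, we obtain $\beta_\varepsilon$ with $\beta_\varepsilon(0)=1$ and $\beta_\varepsilon(x_\chi)\to1$ as $\varepsilon\to0$. The two functions of the pair are nonnegative and supported within $O(\varepsilon)$ of $K$. Their orbital integrals are invariant under $K\cap T$ and have bounded total mass on $T$.

If $\gamma$ tends to a regular element of $K\cap T$ and $x^{-1}\gamma x$ tends to $K$, then $x$ tends to $TK$ in $T\backslash G$, and so $v_T^G(xo)\to0$. By (\ref{E:log}), a small neighbourhood of the singular set of $K\cap T$ contributes little, uniformly in $\varepsilon$. Hence each term of the defect tends to $0$ in $L^1(T)$, and $c_\chi=0$.
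\end{proof}

Although we have only used the Casimir operator, we can recover the whole centre of the enveloping algebra, by a commutator formula of Harish-Chandra.

\begin{cor}\label{C:centre}
The space of functions $J(\,\cdot\,,\tf)$ on $T$, for $(\tf,f)\in\cM(G)$, is stable under all $W$-invariant holomorphic or antiholomorphic differential operators with constant coefficients.
\end{cor}

\begin{proof}
Let $z$ be such a holomorphic operator, homogeneous of degree $d$. The algebraic differential operators of order at most $d$ on $T$ form a finitely generated $\C[T]^W$-module $\mathcal E$. Let $\mathcal N$ be the submodule generated by the operators ${\rm ad}(\Omega_T)^dp={\rm ad}(\Delta)^dp$, for $p\in\C[T]^W$. It preserves our space, by Proposition \ref{P:complex}.

If $z^\flat$ is the polynomial on $\mathfrak t$ dual to $z$, then ${\rm ad}(\Delta)^dz^\flat=2^dd!\,z$. Given $t\in T$, choose $p$ which agrees with $z^\flat(\log(\gamma/t))$ to high order at $t$. This is possible since that germ is invariant under the stabiliser of $t$. It follows that $z\in\mathcal N+\mathfrak m^k\mathcal E$ for every maximal ideal $\mathfrak m$ of $\C[T]^W$ and every $k$. By Krull's intersection theorem, $z\in\mathcal N$. The antiholomorphic case is the same.
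\end{proof}

\subsection{\bf Example}
Let $G=\SL_2(\C)$ and let $f$ be spherical. Write $\alpha(\gamma)=e^{l+i\theta}$ and $J(\gamma,f)=g(l)$. Up to a constant,
\[ J_T^G(\gamma,f)=\int_{|l|}^\infty g(u)\,\mathcal P(u,\theta)\,du,\qquad\mathcal P(u,\theta)=\frac{\sinh u}{\cosh u-\cos\theta}. \]
The matching of spherical pairs is then the distribution relation for the Poisson kernel: $\sum_{j\bmod n}\mathcal P(u,\theta+2\pi j/n)=n\,\mathcal P(nu,n\theta)$.

\section{\bf Comparison of Trace Formulas}\label{S:global}

\subsection{\bf The trace formula for covers}
Let $f$ be a test function on either adelic cover. Let $J(f)=\sum_\chi J_\chi(f)$ be Arthur's noninvariant distribution, applied to the integral of $f$ over $A_G^+$. Here $\chi$ runs over cuspidal data. We need the following results of Arthur, extended to covers in \cite{L1,L3}.

\begin{itemize}
\item[(T1)] If $f$ is supported on regular semisimple elements at some place, then
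\[ J(f)=\sum_\gamma{\rm vol}(T(F)\backslash T(\A)^1)\int_{A_G^+}J_M^G(a\gamma,f)\,da. \]
The sum is over the regular classes of $G(F)$ which are good at every place, with $T=Z_G(\gamma)$ and $M=Z_G(A_T)$.

\item[(T2)] $J_\chi(f)$ is a finite sum of absolutely convergent integrals
\[ \frac{|W_M|}{|W|}\,|\det(w-1\,|\,\fa_M^L)|^{-1}\int_{i(\fa_L^G)^*}\tr\big(\cM_L(P,\lambda)M_{P|P}(w,0)I_P(\lambda,f)_\chi\big)\,d\lambda. \]
It runs over $M\subset L$ and $w\in W^L(M)_{\rm reg}$, and $I_P(\lambda)$ is induced from the discrete spectrum of the cover of $M$. The terms with $L=G$ constitute $I_{\rm disc}(f)$. For a fixed level and infinitesimal character, they form a finite linear combination of irreducible characters.

\item[(T3)] $J_\chi(f)$ and $J(f)$ are the values at $0$ of polynomials $J^{\mathsf T}_\chi(f)$ and $J^{\mathsf T}(f)=\sum_\chi J_\chi^{\mathsf T}(f)$ of bounded degree. If $f$ is supported in $\{\log\|x\|\leq N\}$ and $\alpha(\mathsf T)>C_0(1+N)$ for all simple roots $\alpha$, then
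\[ J_\chi^{\mathsf T}(f)=\sum_{P,\sigma}\int_{i(\fa_P^G)^*}\tr\big(E^{\mathsf T}_{\chi,\sigma}(\lambda)\,I_P(\lambda,f)_{\chi,\sigma}\big)\,d\lambda. \]
Here $\sigma$ runs over the discrete spectrum of the Levi factor of $P$. The operators $E^{\mathsf T}_{\chi,\sigma}(\lambda)$ are positive, being given by inner products of truncated Eisenstein series \cite[\S 4]{L3}.
\end{itemize}

Let $J^b(f)$ denote the sum in (T1), formed with base points $b_v$ at finitely many finite places. The product formula for $(G,M)$-families \cite[Lemma 6.3]{A1} gives
\[ v_M^G(xb)=\sum_{P\supset M}v_M^P(xo)\,u_P(k_P(x)). \]
Here $k_P(x)$ is the compact Iwasawa component, $u_P(k)$ is a polynomial in $H_P(kb)$, and $u_G=1$. As in \cite[Lemma 8.2]{A1}, it follows that
\begin{equation}\label{E:base}
J^b(f)=J(f)+\sum_{T_0\subset P\neq G}\frac{|W_L|}{|W|}\int_{i(\fa_L^G)^*}J^L(f_{P,b}\cdot e^{\lambda\circ H_L})\,d\lambda.
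\end{equation}
In this formula, $J^L$ is the distribution $J$ for the Levi factor $L$, and $f_{P,b}$ is the constant term of $f$, weighted by $u_P$ at the finite places.

\subsection{\bf Isolating the discrete part}
Fix real numbers $x=(x_v)_{v|\infty}$. Let $I^x(f)$ be the part of $I_{\rm disc}(f)$ on which each $\Omega_v$ acts by $x_v$. On unitary representations with given $K$-types, $\Omega_v$ is real and bounded above by some $C>x_v$. Choose $\beta_v\in\mathcal B$ such that $\beta_v(x_v)=1$, $|\beta_v|<1$ elsewhere on $(-\infty,C]$, and $\beta_v\to0$ at $-\infty$. For example, take $\beta_v(C-s^2)$ to be a multiple of $s^{-2}\sin^4(as)$ for a suitable $a$. Put $f_k=\prod_v\beta_v(\Omega_v)^kf$. The next lemma is a form of the argument of \cite[II, \S\S 6--7]{A4}.

\begin{lemma}\label{L:limit}
If $f$ is as in (T1) and $C$ is large enough, then $J^b(f_k)\to I^x(f)$ as $k\to\infty$.
\end{lemma}

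\begin{proof}
For the given level and $K$-types, there is a finite set $\Xi$ of cuspidal data outside which the multiplier $\prod_v\beta_v$ has absolute value at most $1/2$. By the Dixmier-Malliavin theorem, write $f$ as a finite sum $\sum f'*f''$, and let $h=\frac12\sum(f'*f'^*+f''^**f'')$. By (T3) and the Cauchy-Schwarz inequality,
\[ \sum_{\chi\notin\Xi}|J_\chi^{\mathsf T}(f_k)|\leq2^{-k}J^{\mathsf T}(h), \]
once every $\alpha(\mathsf T)$ exceeds a fixed multiple of $1+k$. Polynomial interpolation gives $\sum_{\chi\notin\Xi}|J_\chi(f_k)|\leq2^{-k}(2+k)^{O(1)}$, which tends to $0$.

For $\chi\in\Xi$, apply dominated convergence in (T2). If $L\neq G$, the eigenvalue of $\Omega_v$ is a nonconstant polynomial in $\lambda$, so the integral tends to $0$. The terms with $L=G$ tend to $I^x(f)$. The same two steps apply to the other terms of (\ref{E:base}). They all tend to $0$, because of the additional integral over $\lambda$.
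\end{proof}

\subsection{\bf The comparison}
Let $I_\nu$ and $\tilde I_\nu$ be the parts of the two distributions $I_{\rm disc}$ with infinitesimal characters $\nu$ and $\nu/n$. Consider $\tf=\otimes\tf_v$ and $f=\otimes f_v$, where $f_v$ is a transfer of $\tf_v$ for $v\in S$, and both are units for $v\notin S$.

\begin{prop}\label{P:reg}
If $\tf_v$ is supported on regular elements for one finite $v\in S$, then $\tilde I_\nu(\tf)=I_\nu(f)$.
\end{prop}

\begin{proof}
By Proposition \ref{P:finite}, we may assume that the pairs at the finite places are matched for base points $b_v$, and that at one place they have regular and $n$-regular support. Assume first that the archimedean pairs lie in $\cM(G)$. By Proposition \ref{P:unit} and Lemma \ref{L:formal}(b), the adelic pair is matched.

By Lemma \ref{L:good}, the classes which contribute to $J^b(\tf)$ are of the form $\gamma=\delta^n$, and the rational lift of $\gamma$ is $[\delta]$. By Lemma \ref{L:tors}(a), the classes whose $n$-th power is that of $\gamma$ are represented, without repetition, by the $t\delta$ with $t\in A_M[n]$. They have the same centraliser. If $d=\dim A_G$, then
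\[ \sum_{t\in A_M[n]}\int_{A_G^+}J_M^G(at\delta,f)\,da=n^d\int_{A_G^+}J_M^G(a^n\gamma,\tf)\,da=\int_{A_G^+}J_M^G(a\gamma,\tf)\,da. \]
Hence $J^b(\tf)=J^b(f)$. By Proposition \ref{P:complex}(a), this remains true after applying $\prod_v\beta_v^k$ to the pair. Lemma \ref{L:limit} then gives $\tilde I^{x/n^2}(\tf)=I^x(f)$. These are finite sums of characters, and Corollary \ref{C:centre} separates their infinitesimal characters. This proves the proposition for such pairs.

Now fix $\nu$ and the functions at the finite places. Every irreducible character of a complex group is a finite combination of principal series characters. So for arbitrary $\tf_\infty$,
\[ \tilde I_\nu(\tf)-I_\nu(f)=\int_{T_0(F_\infty)}J(\gamma,\tf_\infty)\,\Psi(\gamma)\,d\gamma, \]
where $\Psi$ is a Weyl-invariant finite combination of characters of $T_0(F_\infty)$. By Proposition \ref{P:complex}(b), (c) and the Stone-Weierstrass theorem, $\Psi$ vanishes on a nonempty open set. Hence $\Psi=0$.
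\end{proof}

\section{\bf Unramified Representations}\label{S:hecke}

It remains to remove the support condition and to separate the Satake parameters. We use the elementary functions of Labesse \cite{La1}. The role of the unit element in Lemma \ref{L:hecke}(b) is modelled on Hales \cite{Ha}.

\subsection{\bf Iwahori-Hecke algebras}
Let $v\notin S$, with uniformiser $\varpi$ and residue field of order $q$. In the notation of \cite{GG}, let $\Lambda=Y_{Q,m}$ and $m_\alpha=m/\gcd(m,Q(\alpha^\vee))$. By (\ref{E:H}), the corresponding objects for $\tG$ are $n\Lambda$ and $nm_\alpha$. Both genuine Iwahori-Hecke algebras have Bernstein presentations \cite{Sa,GGK}. The map $[\,\cdot\,]$ on the centres of the covering tori is a $W$-equivariant homomorphism, and it takes the Steinberg element $h_\alpha(\varpi^{m_\alpha})$ to $h_\alpha(\varpi^{nm_\alpha})$. It therefore identifies the two algebras.

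After the choice of an unramified distinguished character \cite[\S 6]{GG}, each is the affine Hecke algebra $\cH$ with parameter $q$, lattice $\Lambda$ and roots $a=m_\alpha\alpha^\vee$. It is generated by elements $\theta_\lambda$ ($\lambda\in\Lambda$) and $T_s$. Inside $\C(\Lambda)\rtimes W$, one has, for the reflection $s$ in a simple root $a$,
\begin{equation}\label{E:bern}
T_s-q=\frac{1-q\theta_{-a}}{1-\theta_{-a}}\,(s-1).
\end{equation}
For a standard Levi subgroup $L$, let $e_L$ be the idempotent of the corresponding parahoric subgroup $\mathcal J\subset K$.

\begin{lemma}\label{L:elem}
Let $\lambda\in\Lambda$ be dominant with stabiliser $W_L$. The function $\theta_\lambda e_L$ on $\bG_v$ is a transfer of the function $\theta_\lambda e_L$ on $\tG_v$. For $L=T_0$, the latter has regular support.
\end{lemma}

\begin{proof}
Let $z\in Z(\overline L)$ lift $\lambda(\varpi)$. Up to a common scalar, the two functions are the anti-genuine characteristic functions of $\mathcal Jz\mathcal J$ and $\mathcal J[z]\mathcal J$, each multiplied by the square root of the modulus character. The contraction argument of \cite{C,La1} shows that every element of $\mathcal Jz\mathcal J$ is $\mathcal J$-conjugate into $z(K\cap L)$. It also shows that, for compact $l\in L$, the relation $x^{-1}zlx\in\mathcal Jz\mathcal J$ forces $x\in L\mathcal J$. The same holds for $[z]$. The modulus characters cancel the ratios of the discriminants of $G$ and $L$. Thus the orbital integrals at $zl$ and $[zl]=[z][l]$ are those of the units of $L$ at $l$ and $[l]$, and they vanish on the other classes. We conclude by Proposition \ref{P:unit} for $L$.
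\end{proof}

\subsection{\bf Spherical multiplicities}
Let $Z$ be a complex linear combination of finite-dimensional $\cH$-modules. For $c\in{\rm Hom}(\Lambda,\C^\times)$, let $m_c^L(Z)$ be the dimension of the generalised $c$-eigenspace of $\C[\Lambda]^{W_L}$ on $e_LZ$. Thus $m_c^G(Z)$ is the multiplicity of the spherical module with parameter $c$. The weight lattice of the roots $a$ acts on $\cH$ by the automorphisms $\Ad\theta_\mu$.

\begin{lemma}\label{L:hecke}
One has $m_c^G(Z)=0$ for all $c$, in each of the following cases:
\begin{itemize}
\item[(a)] $Z$ is invariant under all $\Ad\theta_\mu$, and $\tr(\theta_\lambda|Z)=0$ for all $\lambda\in\Lambda$;
\item[(b)] $\tr(\theta_\lambda e_L|Z)=0$ for all standard $L\subset G$ and all $\lambda\in\Lambda^{W_L}$.
\end{itemize}
\end{lemma}

\begin{proof}
The lemma is clear for a torus. Both hypotheses pass to the restriction of $Z$ to a parabolic subalgebra. By induction, $m_c^L(Z)=0$ for all $c$ and all $L\neq G$.

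Suppose that $|c|$ is not $W$-invariant. Conjugate $c$ into Langlands position, and let $W_L$ be the stabiliser of $|c|$. The irreducible modules with weight $c$ are the Langlands quotients attached to the summands $\sigma$ of the principal series of $L$ at $c$. In such a quotient, the part with central character $W_Lc$ is $\sigma$. By the Gindikin-Karpelevich formula, the quotient is spherical if and only if $\sigma$ is. So $m_c^G(Z)=m_c^L(Z)=0$.

Now suppose that $|c(a)|=1$ for all roots $a$. Let $E$ be a module with central character $Wc$, and $E_c$ its generalised weight space. The elements $1-q\theta_{-a}$ are invertible on $E$, so (\ref{E:bern}) defines an action of $W$ on $E$. We have $e_LE=E^{W_L}$, since $e_L$ and the averaging idempotent of $W_L$ have the same image in the faithful polynomial representation. Let $\xi$ be the character of the stabiliser $W_c$ on $Z_c$. Then $m_c^L(Z)$ is the average of $\xi$ over $W_c\cap W_L$. Applying this to the conjugates of $c$, we see that $\xi$ sums to zero over $W_c\cap W'$ for every proper parabolic subgroup $W'$ of $W$.

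Let $W_c^0$ be generated by the reflections $s_a$ with $c(a)=1$. By (\ref{E:bern}), the Demazure operators for these roots act on $E_c$. Together with the completion $\mathcal O$ of $\C[\Lambda]$ at $c$, they generate the matrix algebra ${\rm End}_{\mathcal O^{W_c^0}}(\mathcal O)$. Hence, as a $W_c$-module, $E_c$ is the tensor product of $E_c^{W_c^0}$ with the coinvariant algebra of $W_c^0$. The latter is the permutation representation on the chambers of $W_c^0$. Therefore $\xi(w)=0$ unless $w$ fixes such a chamber.

In case (a), twisting by $\Ad\theta_\mu$ multiplies $\xi(w)$ by $c(\mu-w\mu)$. By Steinberg's connectedness theorem, these factors are all $1$ only if $w\in W_c^0$. So $\xi$ is supported at $1$, and $\xi(1)=m_c^{T_0}(Z)=0$.

In case (b), inclusion-exclusion shows that $\xi$ sums to zero over the elements of $W_c$ which lie in a proper parabolic subgroup. If $m_c^G(Z)\neq0$, then $\xi(w)\neq0$ for some $w$ with no fixed vector in the span of the roots. This $w$ fixes a chamber of $W_c^0$, and hence the sum of its positive roots. So $W_c^0=1$. The restriction of $c$ to the root lattice is then the exponential of an interior point of an alcove. That point is fixed by an automorphism of the alcove with linear part $w$, so it is the barycentre.

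Two such characters $c$ which agree on $\Lambda^W$ are $W$-conjugate. Indeed, after conjugation they differ by the exponential of a coweight, and translation by a coweight takes a barycentre to a barycentre. So each restriction to $\Lambda^W$ supports at most one orbit with $m_c^G(Z)\neq0$. The hypothesis for $L=G$ shows that there is none.
\end{proof}

The traces in Lemma \ref{L:hecke} are finite sums of characters of $\lambda$. It therefore suffices to know that they vanish for the $\lambda$ of Lemma \ref{L:elem}.

\subsection{\bf The adjoint action}
To realise the automorphisms $\Ad\theta_\mu$, let $G'=G\rtimes T_{ad}$, with cocharacter lattice $Y\oplus Y_{ad}$. Choose a projection $p$ of $Y$ onto the coroot lattice. The form
\[ Q'(y,\mu)=Q(y)+B_Q(p(y),\mu) \]
is integral and $W$-invariant, since $B_Q(\alpha^\vee,\mu)=Q(\alpha^\vee)\langle\alpha,\mu\rangle$. It extends our covers to $G'$. We require $S$ to be so large that these covers are unramified outside $S$.

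The weight lattice of the roots $a$ consists of those $\mu\in Y_{ad}$ with $m_\alpha\,|\,\langle\alpha,\mu\rangle$ for all $\alpha$. For such $\mu$, the element $(0,\mu)$ lies in $Y'_{Q',m}$. The Bernstein presentation for $G'$ then shows that $\Ad\theta_\mu$ acts on modules as conjugation by $\mu(\varpi)$ does on $\bG_v$, and as conjugation by $\mu(\varpi)^n$ does on $\tG_v$.

\subsection{\bf Proof of Theorem \ref{T:A}}
Fix $\nu$, and a function $\tf_S=\otimes\tf_v$ with transfer $f_S$. For $v\notin S$, there is a combination $Z$ of finitely many $\cH$-modules such that
\[ \tr(h|Z)=\tilde I_\nu(\tf_S\otimes h)-I_\nu(f_S\otimes h)\qquad\text{for $h\in\cH$,} \]
with units at the remaining places.

First choose $v$ to be a principal prime, with a generator $\varpi\in F$ which is very close to $1$ at the finite places of $S$. Conjugation by the rational elements $\mu(\varpi)$ and $\mu(\varpi)^n$ of $G'$ preserves the distributions $I_{\rm disc}$. It is inner at the places of $S$, and it preserves the units outside $S\cup\{v\}$. Hence $Z$ is invariant under all $\Ad\theta_\mu$. By Lemma \ref{L:elem} and Proposition \ref{P:reg} for $S\cup\{v\}$, we have $\tr(\theta_\lambda|Z)=0$. Lemma \ref{L:hecke}(a) gives $\tr(e_G|Z)=0$. In other words, Proposition \ref{P:reg} holds without its support condition, for every large $S$.

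Now let $v\notin S$ be arbitrary. Apply what we have just proved to $S\cup\{v\}$ and to all the functions of Lemma \ref{L:elem}. By Lemma \ref{L:hecke}(b), $\tr(h|Z)=0$ for every spherical $h$. Repeating this step, we may insert arbitrary spherical functions at any finite set of places outside $S$. For fixed $\nu$, $\tf_S$ and $f_S$, only finitely many families $c$ occur, and the spherical functions separate them. This proves the theorem. \qed

\section{\bf The Discrete Spectrum}

\subsection{\bf Proof of Theorem \ref{T:B}}
Take $S$ large enough for all the standard Levi subgroups. By induction on $G$, we prove the theorem together with the following claim: a type in the discrete spectrum of $\tG$ is either Eisenstein or occurs in the discrete spectrum of $\bG$.

Suppose that $\tau$ is not Eisenstein. By the claim for proper Levi subgroups, $\tau$ is not induced from the discrete spectrum of any proper $\widetilde M$ either. So only the terms with $M=L=G$ in (T2) contribute to $I_\tau$ and $\tilde I_\tau$. These are the traces on $V_\tau$ and $\tilde V_\tau$, and Theorem \ref{T:A} gives their equality. Since every $\tf$ has a transfer, $\tilde V_\tau$ is determined by the linear independence of characters. In particular, $\tilde V_\tau\neq0$ implies $V_\tau\neq0$, which is the claim. \qed

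\subsection{\bf Proof of Corollary \ref{C:C}}
Part (i) is the claim just proved. For (ii) and (iii), take spherical functions at infinity, with $\tr\pi_\infty(f_\infty)=1$.

For (ii), let $f_v$ be the projection, to the Bernstein component of $\pi_v$, of the idempotent of a small compact open subgroup. Then $\tr(f|V_\tau)>0$. If an irreducible representation of a Levi subgroup $L$ has nonzero trace on the constant term of $f_v$, then $A_L[n]$ acts trivially on it, by hypothesis. By the density of characters, the orbital integrals of $f_v$ on $L$ are invariant under $A_L[n]$. So $f_v$ is a transfer by Proposition \ref{P:finite}, and $\tilde V_\tau\neq0$.

For (iii), let $r=\dim T_0$. At a finite $v\in S$, take $a\in T_0(F_v)$ strictly dominant. Choose $f_v$ with orbital integrals $\chi_v^{-1}$ on $aT_0(\mathcal O_v)$, and zero on the classes which do not meet this set. It is a transfer, since $\chi_v$ is trivial on $T_0[n]$ by (\ref{E:tdelta}). By Casselman's formula \cite{C}, whose proof applies to covers without change, both traces are computed on the Jacquet modules along a Borel subgroup.

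The $n$-th power map of $T_0(F_v)$ has degree $n^r$ and Jacobian $|n|_v^r$. The irreducible genuine representations of the covering torus have dimension $n^r|n|_v^{-r/2}$. So the contribution of an exponent on $\tG_v$ is $|n|_v^{r/2}$ times that of the corresponding exponent on $G_v$. The spherical transforms at a complex place differ by the same factor $|n|_v^{r/2}$. The product of these factors over $S$ is $1$.

Letting the elements $a$ vary, we find that $\otimes\tilde\chi_v$ and $\otimes\chi_v$ occur equally often in the Jacquet modules of $\tilde V_\tau^{K_\infty}$ and $V_\tau^{K_\infty}$. Only $\tilde\pi$ and $\pi$ have these exponents, and each has them with multiplicity $\prod_v|W_{\chi_v}|$. This proves (iii). \qed

\section{\bf Questions}

We end with the points which our argument leaves open.

\begin{itemize}
\item[(a)] (Bad primes) For a simple group with its basic form $Q$, Theorem \ref{T:A} reduces any degree to its part $m$ composed of primes dividing $|W|$. For these primes Lemmas \ref{L:tors} and \ref{L:good} fail, and one expects endoscopic terms to appear.

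\item[(b)] (Local correspondence) Wherever the local transfer matches irreducible characters, Theorem \ref{T:B} becomes an equality of individual multiplicities. A multiplicity formula for $\bG$ then gives one for $\tG$. Is this so for all unitary representations, including at the wild places?

\item[(c)] (Eisenstein types) To extend Theorem \ref{T:B} to these types, one has to match the terms $\tr(M_{P|P}(w,0)I_P(0,f))$ separately. This calls for a local intertwining relation between the two covers.
\end{itemize}

\end{document}
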